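\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\p}{\partial}
\newcommand{\Rp}{\mathcal R^+}
\newcommand{\Mp}{\mathcal M^+}
\newcommand{\Pos}{\operatorname{Pos}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\conn}{\mathbin{\#}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Moduli spaces on totally non-spin manifolds]{Moduli spaces of positive
scalar curvature metrics on totally non-spin manifolds}
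\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every dimension $n\ge 4$ there are closed oriented manifolds with
non-spin universal cover whose moduli space of positive scalar curvature metrics
has infinitely many components. The components are distinguished by a bordism
obstruction that comes from minimal hypersurfaces and flat orbifolds. For a
suitable fundamental group, the conclusion holds for every such manifold that
admits positive scalar curvature, after a fixed number of stabilizations if
$n=4$. For $n\ge 5$ we also give examples with free abelian fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we construct, in all dimensions $n\ge 4$, closed manifolds that have
no spin cover and whose moduli space of metrics of positive scalar curvature has
infinitely many components.

For a closed manifold $M$, let $\Rp(M)$ be the space of metrics of positive scalar
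curvature (PSC) with the $C^\infty$ topology, and let
\[
\Mp(M)\;=\;\Rp(M)/\Diff(M)
\]
be the moduli space. The model for our main result is a theorem of Botvinnik and
Gilkey \cite{BG}: if $M$ is a spin manifold of dimension $4k-1\ge 7$ with
non-trivial finite fundamental group, then $\Mp(M)$ is either empty or has
infinitely many components. Their proof compares the $\eta$--invariants of the
Dirac operator twisted by flat bundles. Kreck and Stolz \cite{KS} had used a
different combination of $\eta$--invariants to treat simply connected manifolds,
and there are extensions to infinite groups with torsion due to Piazza and Schick
\cite{PS} and to Xie and Yu \cite{XY}. Mrowka, Ruberman and Saveliev \cite{MRS}
obtained infinitely many components for certain spin manifolds of dimension
$4k\ge 8$, and arbitrarily many in dimension four, by means of index theory on
infinite cyclic covers.

All of these results rest on the Lichnerowicz formula, which requires a spin
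structure at least on the universal cover. A manifold whose universal cover is not
spin is called \emph{totally non-spin}. For such manifolds, what is known about
components concerns $\Rp(M)$. Ruberman \cite{Rub} found simply connected
$4$--manifolds for which this space has infinitely many components, and Kastenholz
and Reinhold \cite{KR} obtained higher dimensional examples from mapping tori. In
both cases the metrics are pull-backs of one another, so they define a single
point of $\Mp(M)$. Frenck and Hertl \cite{FH} have recently detected non-trivial
classes in $\pi_k(\Rp(M))$, including $k=0$, for a large class of totally non-spin
manifolds of dimension $n\ge 6$. Their invariant of a pair of metrics is
represented by a closed $(n+1)$--manifold. Pulling back one of the metrics by a
diffeomorphism can change it by the class of a mapping torus, so it does not by
itself descend to the moduli space. To our knowledge, it has remained open in
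every dimension whether a totally non-spin manifold can have a disconnected moduli
space.

Our main theorem answers this question.

\begin{thm}\label{T:main}
For every $n\ge 4$ there is a finitely presented group $\Gamma_n$ with the
following property. Let $M$ be a closed connected oriented totally non-spin
$n$--manifold with $\pi_1(M)\cong\Gamma_n$ that admits a PSC metric.
\begin{enumerate}
\item If $n\ge 5$, then $\pi_0(\Mp(M))$ is infinite.
\item If $n=4$, then $\pi_0(\Mp(M\conn r\,(S^2\times S^2)))$ is infinite, where
$r$ is a constant that does not depend on $M$.
\end{enumerate}
\end{thm}

Manifolds as in the theorem exist in each dimension $n\ge4$; see Remark
\ref{R:exist}. This range is optimal, because oriented manifolds of dimension at
most three are spin. (In dimension three the moduli space is also connected if it
is non-empty, by Marques \cite{Mar}.)

The group $\Gamma_n$ has infinitely many conjugacy classes of involutions, and
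these are what we use to tell metrics apart. In dimensions $n\ge 5$, a second
argument gives examples without torsion, at the price of restricting the manifold.

\begin{thm}\label{T:abelian}
Let $n\ge 5$, and let $H$ be a compact connected oriented $(n+1)$--manifold built
from handles of index at most two, with $\pi_1(H)\cong\Z^{n+1}$. If $M=\p H$ is
totally non-spin, then $\pi_0(\Mp(M))$ is infinite.
\end{thm}

The two theorems detect different phenomena. The metrics in Theorem \ref{T:main}
represent distinct classes in the PSC bordism group, while those in Theorem
\ref{T:abelian} all represent zero. Neither argument says anything about finite
fundamental groups, or about torsion-free groups in dimension four.

\subsection{An outline of the proofs}
The only obstruction to positive scalar curvature that we use is the theorem of
Schoen and Yau that a PSC manifold has no map of non-zero degree to a torus.

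Let $m\ge 4$ be even. Removing neighborhoods of the singular points from the flat
orbifold $T^m/\pm1$ leaves a manifold bounded by $2^m$ copies of $\RP^{m-1}$. We
show that these projective spaces do not bound a PSC manifold over the orbifold
fundamental group. If they did, a double cover could be capped off to a closed PSC
manifold, and a count of fixed points would show that it maps to $T^m$ with odd
degree. This gives a class in the PSC bordism group that vanishes in ordinary
bordism. As in \cite{MRS}, we reach even dimensions by crossing with a circle.

Next, we map the orbifold group into $\Gamma_n$ in infinitely many ways. The group
$\Gamma_n$ contains involutions that give classes $e_j$, $j\in\Z$. If we write
$t^j$ for $e_j$, the $k$-th map sends the above class to
\[
(1+t^k)(1+t)^{m-1}\pmod 2.
\]
Applying the parity obstruction in finite covers shows that these classes are
distinct. They all come from a single compact manifold, and this lets us realize
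them on a single $n$--manifold even when $n=4$. Finally, $\Out(\Gamma_n)$ is
finite, so diffeomorphisms can identify only finitely many of them at a time.

For Theorem \ref{T:abelian}, we define the degree of a map from a PSC
null-bordism of $M$ to $T^{n+1}$. To do so, we write the top class of the torus as
a product of two classes that vanish on $M$. This is the device by which Kreck and
Stolz \cite{KS} define characteristic numbers for manifolds with boundary. The
theorem of Schoen and Yau replaces the index theorem in showing that the result
depends only on the metric on $M$.

\subsection{Organization}
Section \ref{S:pos} collects the facts about PSC bordism that we need. The parity
obstruction is proved in Section \ref{S:parity}. In Section \ref{S:group} we
construct $\Gamma_n$ and the infinite family of bordism classes. Section
\ref{S:realize} realizes these classes on a fixed manifold and completes the proof
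of Theorem \ref{T:main}. Theorem \ref{T:abelian} is proved in Section
\ref{S:abelian}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Positive scalar curvature bordism}\label{S:pos}

We first fix conventions and state the geometric results on which the paper
depends. Manifolds are smooth, compact and oriented, apart from infinite covers.
Diffeomorphisms are allowed to reverse orientation. A PSC metric on a manifold
with boundary is always required to be a product near the boundary.

\subsection{Surgery and tori}
The first result is the form of the surgery theorem of Gromov--Lawson \cite{GL}
and Schoen--Yau \cite{SY1} that applies to bordisms.

\begin{theorem}[Gajer \cite{Gaj}; see also \cite{Carr,Wal}]\label{T:surgery}
Let $P$ be a closed $n$--manifold, possibly empty, and let $U$ be obtained from
$P\times[0,1]$ by attaching handles of index at most $n-2$ along $P\times\{1\}$.
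Then every PSC metric on $P\times\{0\}$ extends to a PSC metric on $U$.
\end{theorem}

\begin{theorem}[Schoen--Yau \cite{SY1,SY2}]\label{T:torus}
If a closed oriented $d$--manifold admits a PSC metric, then every map from it to
the torus $T^d$ has degree zero.
\end{theorem}

We apply Theorem \ref{T:torus} with $d=n+1$. For $n\le 6$ this is the classical
case \cite{SY1}; for larger $n$ we rely on \cite[Section 2]{SY2}. We also use the
standard fact that two metrics in the same path component of $\Rp(M)$ are
\emph{concordant}, that is, they are the boundary values of a PSC metric on
$M\times[0,1]$; see \cite{GL,RS}.

\subsection{The bordism groups}
Let $\pi$ be a discrete group. The group $\Pos_n(\pi)$ consists of classes
$[P,h,u]$, where $P$ is a closed $n$--manifold, $h$ is a PSC metric on $P$, and
$u:P\to B\pi$ is a map. Two triples are equivalent if they cobound an oriented
manifold over which the maps extend and the metrics extend to a PSC metric;
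compare \cite{RS}. Addition is disjoint union, and the negative of a class is
obtained by reversing the orientation.

A homomorphism $\psi:\pi\to\pi'$ induces $\psi_*:\Pos_n(\pi)\to\Pos_n(\pi')$, and
inner automorphisms induce the identity. If $\pi'\subset\pi$ has finite index,
pulling back the covering $B\pi'\to B\pi$ defines a transfer homomorphism
$\Pos_n(\pi)\to\Pos_n(\pi')$. Forgetting the metric gives a homomorphism to the
oriented bordism group $\Omega_n(B\pi)$.

\subsection{Components of the moduli space}
A \emph{marking} of a connected manifold $M$ is a map $u:M\to B\pi$ that induces
an isomorphism of fundamental groups. Up to homotopy, two markings differ by an
element of $\Out(\pi)$.

\begin{lemma}\label{L:orbit}
Let $M$ be closed and connected. The path components of $\Mp(M)$ correspond to the
orbits of $\Diff(M)$ on $\pi_0(\Rp(M))$. If $u$ is a marking, then the orbit of
$[M,g,u]$ under $\Out(\pi)\times\{\pm1\}$ depends only on the component of
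$\Mp(M)$ containing $g$.
\end{lemma}

\begin{proof}
The space $\Rp(M)$ is open in a Fr\'echet space, so its path components are open.
The union of the components in one orbit is open and invariant, and its image in
$\Mp(M)$ is path connected. These images therefore partition $\Mp(M)$ into open
path connected sets, which proves the first claim. For the second, concordant
metrics define the same class, changing $u$ changes the class by an element of
$\Out(\pi)$, and $[M,f^*g,u\circ f]=\pm[M,g,u]$ for every diffeomorphism $f$.
\end{proof}

\begin{remark}\label{R:exist}
Let $\pi$ be finitely presented and $n\ge4$. Build an oriented $(n+1)$--manifold
from handles of index at most two according to a presentation of $\pi$, and let
$H$ be its boundary connected sum with the non-trivial $D^{n-1}$--bundle over
$S^2$. Then $\p H$ is totally non-spin and has fundamental group $\pi$. By Theorem
\ref{T:surgery}, it has a PSC metric that extends over $H$. This provides examples
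for both of our theorems.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A parity obstruction}\label{S:parity}

The goal of this section is to show that certain projective spaces are independent
in PSC bordism, although they satisfy a relation in ordinary bordism. Fix $n\ge4$
and write
\[
n+1=m+\ell,\qquad\text{$m$ even},\qquad \ell\in\{0,1\}.
\]
In particular, $m\ge4$.

\subsection{Classes defined by involutions}
Give $P=\RP^{m-1}\times T^\ell$ the product $h$ of the round metric and a flat
metric. This is an orientable PSC manifold of dimension $n$. An element $s$ of
order two in a group $\pi$ defines a homomorphism
\[
\pi_1(P)=\Z/2\times\Z^\ell\longrightarrow\pi\times\Z^\ell
\]
which sends the generator of $\Z/2$ to $s$ and is the identity on $\Z^\ell$. We
denote the resulting class by
\[
e(s)\in\Pos_n(\pi\times\Z^\ell).
\]
It depends only on the conjugacy class of $s$. A reflection of $\R^m$ induces an
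orientation reversing isometry of $P$ that acts trivially on $\pi_1(P)$. Hence
$e(s)$ does not depend on the orientation, and $2e(s)=0$.

\subsection{The crystallographic group}
For $d\ge1$, let $D_d$ be the group of transformations $x\mapsto\pm x+v$ of $\R^d$
with $v\in\Z^d$. Its involutions are the maps
\[
\sigma_v(x)=v-x.
\]
Two of them, $\sigma_v$ and $\sigma_w$, are conjugate if and only if
$v\equiv w\pmod2$. The group $D_1$ is the free product
$\langle\sigma_0\rangle*\langle\sigma_1\rangle$. We regard $D_m$ as the subgroup
of $(D_1)^m$ whose elements have coordinates that are either all translations or
all reflections.

\begin{proposition}\label{P:parity}
Let $v_1,\ldots,v_k\in\Z^m$, and suppose that
\[
e(\sigma_{v_1})+\cdots+e(\sigma_{v_k})=0\quad\text{in}\quad
\Pos_n(D_m\times\Z^\ell).
\]
Then every residue class in $(\Z/2)^m$ occurs an even number of times among the
$v_i$.
\end{proposition}

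\begin{proof}
Let $G=D_m\times\Z^\ell$, acting on $\R^{n+1}=\R^m\times\R^\ell$. Let $V$ be a PSC
null-bordism over $BG$ of the given $k$ copies of $P$, and let $\tilde V\to V$ be
the associated principal $G$--bundle. Over the $i$-th boundary component,
$\tilde V$ is induced from the universal cover $S^{m-1}\times\R^\ell$ with its
action of $\langle\sigma_{v_i}\rangle\times\Z^\ell$. The formula
\begin{equation}\label{E:boundary}
(\xi,\theta)\longmapsto \left(\tfrac12 v_i+\tfrac14\xi,\;\theta\right)
\end{equation}
is equivariant for this action, so it defines a $G$--map from $\p\tilde V$ to
$\R^{n+1}$. Such maps are sections of a bundle with contractible fibers, and
therefore this one extends to a smooth $G$--map on $\tilde V$.

Divide by the translation subgroup $\Z^{n+1}\subset G$. We obtain a double cover
$\hat V\to V$, with free covering involution $\tau$, and a map
\[
f:\hat V\to T^m\times T^\ell\quad\text{such that}\quad f\circ\tau=\rho\circ f,
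\quad\text{where}\quad\rho(x,\theta)=(-x,\theta).
\]
The boundary of $\hat V$ consists of $k$ copies of $S^{m-1}\times T^\ell$. Since
$m\ge3$, the round metric on $S^{m-1}$ extends to a PSC metric on $D^m$. Gluing in
$k$ copies of $D^m\times T^\ell$ thus produces a closed PSC manifold $Z$. Extend
$f$ over $Z$ by formula \eqref{E:boundary}, now with $\xi\in D^m$. By Theorem
\ref{T:torus}, the degree of $f:Z\to T^{n+1}$ is zero.

We compute this degree modulo two in another way. Fix $v\in\Z^m$ and let $q$ be
the image of $(v/2,0)$ in $T^{n+1}$. This is a fixed point of $\rho$, and it does
not lie in $f(\p\hat V)$. The $i$-th copy of $D^m\times T^\ell$ contains exactly
one preimage of $q$ if $v_i\equiv v\pmod2$, and this preimage is a regular point.
Otherwise it contains none.

On $\hat V$, both $f$ and the constant map with value $q$ are equivariant, so they
are sections of the bundle $\hat V\times_{\Z/2}T^{n+1}\to V$. Perturb the first
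section in the interior of $V$ to make it transverse to the second. Then $q$ is a
regular value of $f$, and $\tau$ acts freely on the finite set
$f^{-1}(q)\cap\hat V$. This set has an even number of elements, and so
\[
0=\deg f\;\equiv\;\#\{\,i\;|\;v_i\equiv v \bmod 2\,\}\pmod 2.\qedhere
\]
\end{proof}

\subsection{A relation in ordinary bordism}\label{S:kummer}
Remove from $T^m$ small open balls centered at the $2^m$ fixed points of
$x\mapsto-x$, and let $X_0$ be the quotient of the result by this involution. It
is orientable because $m$ is even. Its universal cover is the complement in $\R^m$
of balls centered at the points of $\frac12\Z^m$, so $\pi_1(X_0)=D_m$. The
boundary of $X_0$ consists of one copy of $\RP^{m-1}$ for each $v\in\{0,1\}^m$,
with fundamental group generated by $\sigma_v$.

Set $X=X_0\times T^\ell$, and give each component of $\p X$ the metric $h$. For
every homomorphism $\phi:D_m\to\pi$ that is injective on the subgroups
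$\langle\sigma_v\rangle$, the product $\phi\times\mathrm{id}$ defines a map
$X\to B(\pi\times\Z^\ell)$, which we also call $\phi$. We have
\begin{equation}\label{E:kummer}
[\p X,h,\phi]\;=\sum_{v\in\{0,1\}^m}e(\phi(\sigma_v)).
\end{equation}
This class vanishes in ordinary bordism. By Proposition \ref{P:parity}, it is
non-zero in PSC bordism when $\phi$ is the identity of $D_m$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The groups $\Gamma_n$}\label{S:group}

We now look for a finitely presented group in which \eqref{E:kummer} takes
infinitely many values, and which has only finitely many outer automorphisms. Our
example is a subgroup of a product of virtually free groups, of the kind
introduced by Stallings \cite{Sta} and Bieri \cite{Bie}. It is known that finite
extensions of such subgroups can have infinitely many conjugacy classes of finite
subgroups; see Leary and Nucinkis \cite{LN}.

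\subsection{Definition}
Let $K$ be the free product of groups of order two with generators $s_j$,
$j\in\Z$, and let $K^{\ev}\subset K$ consist of the words of even length. The
group $D_1$ acts on $K$ by permuting the generators through its action on $\Z$.
Put $L=K\rtimes D_1$. The action on $\Z$ is transitive and the stabilizer of $0$
is $\langle\sigma_0\rangle$, so that
\[
L=A_1*A_2,\qquad A_1=\langle s_0,\sigma_0\rangle\cong(\Z/2)^2,\qquad
A_2=\langle\sigma_1\rangle\cong\Z/2.
\]
Let $L_0=K^{\ev}\rtimes\Z$, where $\Z\subset D_1$ is the group of translations.
This subgroup has index four in $L$.

Let $K_m\subset K^m$ consist of the $m$--tuples of words whose lengths all have
the same parity, and let
\[
\Lambda=\{\,v\in\Z^m\;|\;v_1+\cdots+v_m=0\,\},\qquad
\Delta=\{\,x\mapsto\pm x+v\;|\;v\in\Lambda\,\}\subset D_m.
\]
We define
\[
\Gamma=K_m\rtimes\Delta\;\subset\;K^m\rtimes(D_1)^m=L^m
\qquad\text{and}\qquad\Gamma_n=\Gamma\times\Z^\ell.
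\]
For $J=(j_1,\ldots,j_m)\in\Z^m$, the element $s_J=(s_{j_1},\ldots,s_{j_m})$ is an
involution in $K_m$, and
\begin{equation}\label{E:conj}
\delta\,s_J\,\delta^{-1}=s_{\delta(J)}\quad\text{for}\quad\delta\in\Delta.
\end{equation}

\begin{lemma}\label{L:fp}
The group $\Gamma_n$ is finitely presented.
\end{lemma}

\begin{proof}
By a theorem of Bridson, Howie, Miller and Short \cite[Theorem A]{BHMS}, a
subgroup of a finite product of finitely presented groups is finitely presented
if its projection to every pair of factors has finite index. The projection of
$\Gamma$ to any two factors of $L^m$ contains $L_0\times L_0$, since a third
coordinate can be used to satisfy the equation defining $\Lambda$.
\end{proof}

\subsection{Automorphisms}
We will use two standard properties of $L$. It is finitely generated and virtually
free, hence residually finite, and so every surjection $L\to L$ is an
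automorphism. Moreover, as in any non-trivial free product other than
$\Z/2*\Z/2$, every non-trivial normal subgroup of $L$ has trivial centralizer.

\begin{lemma}\label{L:outL}
The group $\Out(L)$ is finite.
\end{lemma}

\begin{proof}
Up to conjugacy, $A_1$ and $A_2$ are the maximal finite subgroups of $L$, and they
have different orders. After composition with an inner automorphism, any
automorphism therefore preserves $A_1$ and takes $A_2$ to $wA_2w^{-1}$, where $w$
is either trivial or a reduced word that begins in $A_2$ and ends in $A_1$. In the
second case, every element of the subgroup generated by $A_1$ and $wA_2w^{-1}$
either lies in $A_1$ or has reduced length at least five. This subgroup is then
not all of $L$, a contradiction. So $w=1$, and $\Out(L)$ is a quotient of
$\Aut(A_1)$.
\end{proof}

\begin{proposition}\label{P:out}
The group $\Out(\Gamma_n)$ is finite.
\end{proposition}

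\begin{proof}
We begin with $\Gamma$. The coordinate projections $p_i:\Gamma\to L$ are
surjective. Let $C_i$ be the copy of $K^{\ev}$ in the $i$-th factor of $L^m$. It
is a normal subgroup of $\Gamma$ that commutes with $\ker p_i$, and
$\Gamma/(C_1\times\cdots\times C_m)\cong\Z/2\times\Delta$ is virtually abelian.

Let $\chi:\Gamma\to L$ be any surjection. Since $L$ is not virtually abelian,
$\chi(C_i)\ne1$ for some $i$. The subgroup $\chi(\ker p_i)$ centralizes the
non-trivial normal subgroup $\chi(C_i)$, and hence is trivial. Thus $\chi$ is the
composition of $p_i$ with a surjection $L\to L$, which must be an automorphism.

Applying this to $p_i\circ\beta$ with $\beta\in\Aut(\Gamma)$, we find that
$p_i\circ\beta=\beta_i\circ p_{\nu(i)}$ for some $\beta_i\in\Aut(L)$ and some
index $\nu(i)$. The map $\nu$ is a permutation, because $\beta$ would kill $C_j$
for any $j$ outside its image. Therefore, $\beta$ is the restriction of an element
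of the group
\[
\mathcal A=\Aut(L)^m\rtimes \mathfrak S_m
\]
acting on $L^m$, where $\mathfrak S_m$ permutes the factors.

By Lemma \ref{L:outL}, the conjugations by elements of $(L_0)^m$ form a subgroup
of finite index in $\mathcal A$. It suffices to show that an element
$\gamma\in(L_0)^m$ that normalizes $\Gamma$ belongs to $\Gamma$. Write
$\gamma=\kappa v$, with $\kappa\in(K^{\ev})^m\subset K_m$ and $v\in\Z^m$.
Projecting to $(D_1)^m$, we see that translation by $v$ normalizes $\Delta$. It
conjugates $x\mapsto-x$ to $x\mapsto2v-x$, so $2v\in\Lambda$. Hence $v\in\Lambda$
and $\gamma\in\Gamma$. This proves that $\Out(\Gamma)$ is finite.

It remains to treat $\Gamma_n=\Gamma\times\Z$ when $\ell=1$. The group $\Gamma$ is
generated by the involutions $s_J$ and $\sigma_v$, $v\in\Lambda$, so it is the
subgroup of $\Gamma_n$ generated by the elements of finite order. It has trivial
center, because $L$ has trivial center and all the $p_i$ are onto. Hence $\Z$ is
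the center of $\Gamma_n$. Both factors are characteristic, and
$\Out(\Gamma_n)=\Out(\Gamma)\times\{\pm1\}$.
\end{proof}

\subsection{An infinite family of classes}
For $j\in\Z$, let
\[
e_j=e\bigl(s_{(j,0,\ldots,0)}\bigr)\in\Pos_n(\Gamma_n).
\]
It follows from \eqref{E:conj} that $e(s_J)=e_j$ whenever the coordinates of $J$
add up to $j$.

\begin{proposition}\label{P:indep}
The classes $e_1,e_2,e_3,\ldots$ are linearly independent over $\Z/2$.
\end{proposition}

\begin{proof}
Let $S$ be a non-empty finite set of positive integers with largest element $b$.
Put $N=2b+1$ and $a=(b,0,\ldots,0)\in\Z^m$. The subgroup
$\Gamma'=K_m\rtimes N\Lambda$ is normal in $\Gamma$, with finite quotient
$\Delta/N\Lambda$.

For $i=1,\ldots,m$, define $\psi_i:K\to D_1$ by
\[
\psi_i(s_j)=
\begin{cases}
\;\sigma_1,&\text{if } j\equiv a_i\pmod N,\\
\;\sigma_0,&\text{otherwise}.
\end{cases}
\]
Words of even length go to translations and words of odd length go to reflections,
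so the product of the $\psi_i$ maps $K_m$ into $D_m$. This product is invariant
under the action of $N\Lambda$. It therefore extends to a homomorphism
$\psi:\Gamma'\to D_m$ that is trivial on $N\Lambda$. The involution $\psi(s_J)$ is
conjugate to $\sigma_{(1,\ldots,1)}$ if and only if $J\equiv a\pmod N$.

Now transfer $e_j$ to $\Gamma'\times\Z^\ell$. The image of $\pi_1(P)$ lies in this
normal subgroup, so the induced cover of $P$ is trivial, with sheets indexed by
$\Delta/N\Lambda$. By \eqref{E:conj}, applying $\psi\times\mathrm{id}$ to the
transfer of $\sum_{j\in S}e_j$ gives
\begin{equation}\label{E:transfer}
\sum_{j\in S}\;\sum_{\delta\in\Delta/N\Lambda}
e\bigl(\psi(s_{\delta(j,0,\ldots,0)})\bigr)\;\in\;\Pos_n(D_m\times\Z^\ell).
\end{equation}
We count the terms whose involution is conjugate to $\sigma_{(1,\ldots,1)}$. They
correspond to the solutions of
\[
\pm(j,0,\ldots,0)+v\equiv a\pmod N,\qquad j\in S,\quad v\in\Lambda/N\Lambda.
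\]
The group $\Lambda/N\Lambda$ consists of the vectors in $(\Z/N)^m$ with coordinate
sum zero. For given $j$ and sign, there is thus one solution $v$ if
$\pm j\equiv b\pmod N$, and none otherwise. Since $1\le j\le b$ and $N=2b+1$, the
only possibility is $j=b$ with the plus sign. So there is exactly one such term,
and \eqref{E:transfer} is non-zero by Proposition \ref{P:parity}. Hence
$\sum_{j\in S}e_j\ne0$.
\end{proof}

For $k\ge1$, define a homomorphism $(D_1)^m\to K^m$ as follows. On the first
factor, it sends $\sigma_0\mapsto s_0$ and $\sigma_1\mapsto s_k$. On each of the
other factors, it sends $\sigma_0\mapsto s_0$ and $\sigma_1\mapsto s_1$. It
restricts to a homomorphism $\phi_k:D_m\to K_m\subset\Gamma$. Let
\[
y_k=[\p X,h,\phi_k]\in\Pos_n(\Gamma_n),
\]
where $X$ is the manifold of Section \ref{S:kummer}.

\begin{corollary}\label{C:distinct}
The classes $y_1,y_2,\ldots$ are pairwise distinct. In particular, the kernel of
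$\Pos_n(\Gamma_n)\to\Omega_n(B\Gamma_n)$ is infinite.
\end{corollary}

\begin{proof}
For $v\in\{0,1\}^m$ we have $\phi_k(\sigma_v)=s_{(kv_1,v_2,\ldots,v_m)}$, so
\eqref{E:kummer} gives
\[
y_k=\sum_{i=0}^{m-1}\binom{m-1}{i}\,(e_i+e_{k+i}).
\]
If $k>k'\ge1$, then $y_k-y_{k'}$ is a combination of the $e_j$ with $j\ge1$ in
which $e_{k+m-1}$ has coefficient one. It is non-zero by Proposition
\ref{P:indep}. Each $y_k$ lies in the kernel because $\phi_k$ is defined on all of
$X$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Realization on a fixed manifold}\label{S:realize}

The classes $y_k$ must now be turned into metrics on one manifold. For $n\ge5$
this could be deduced from the usual bordism theorem \cite{RS}. For $n=4$ we allow
summands $S^2\times S^2$, as in \cite[Section 9.3]{MRS}. The number of summands
there depends on the number of metrics, and we need a bound that is uniform in
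$k$. The argument below treats all dimensions at once.

\subsection{Surgery on null-homotopic circles}
We recall a well-known fact.

\begin{lemma}\label{L:framing}
Let $M$ be a closed connected totally non-spin manifold of dimension $n\ge4$.
Surgery on any $r$ disjoint framed null-homotopic circles in $M$ yields
$M\conn r\,(S^2\times S^{n-2})$.
\end{lemma}

\begin{proof}
By general position, a homotopy of a link of circles in $M$ can be replaced by an
isotopy. We may therefore assume that the circles form a trivial link in a ball.
Each has two framings, and surgery with one of them adds a summand
$S^2\times S^{n-2}$. Since $M$ is totally non-spin, there is a map $S^2\to M$ on
which $w_2(M)$ is non-zero. Sweeping a circle across this sphere gives, after a
perturbation, an isotopy that misses the other circles and returns the circle to
its original position. The normal bundles along this isotopy form a bundle over
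$S^1\times S^1$ with $w_2\ne0$, so the isotopy interchanges the two framings. Thus
every circle may be given the desired framing.
\end{proof}

\subsection{The construction}

\begin{proposition}\label{P:realize}
Let $n\ge4$, let $W$ be a connected $(n+1)$--manifold, and let $h$ be a PSC metric
on $\p W$, which may be empty. There is an integer $r\ge0$, depending only on $W$
and equal to zero if $n\ge5$, with the following property.

Let $M$ be a closed connected totally non-spin $n$--manifold with a PSC metric $g$
and a marking $u:M\to B\pi$, and let $\phi:W\to B\pi$ be any map. Then
$M_r=M\conn r\,(S^2\times S^{n-2})$ has a PSC metric $g_\phi$ and a marking
$u_\phi$ such that
\begin{equation}\label{E:realize}
[M_r,g_\phi,u_\phi]=[M,g,u]+[\p W,h,\phi]\quad\text{in}\quad\Pos_n(\pi).
\end{equation}
\end{proposition}

\begin{proof}
Fix a handle decomposition of $W$ with a single $0$--handle and with the handles
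attached in order of index. Let $a$ be the number of $1$--handles and $b$ the
number of $2$--handles. For $i=1,2$, let $W_i$ be the union of the handles of
index at most $i$, pushed into the interior of $W$. Then $Y=\p W_2$ is obtained
from $\p W_1$ by surgery on framed circles $d_1,\ldots,d_b$.

Let $E$ be the closure of $W-W_2$. Turned upside down, $E$ is built on $\p W$ from
handles of index at most $n-2$. By Theorem \ref{T:surgery}, the metric $h$ extends
to a PSC metric on $E$. Its restriction $h_Y$ to $Y$ satisfies
\begin{equation}\label{E:Y}
[Y,h_Y,\phi]=[\p W,h,\phi].
\end{equation}

Form $M\conn\p W_1$, using a disk in $\p W_1$ that misses the circles $d_j$ and
the belt spheres of the $1$--handles. Extend $u$ and $\phi$ over the $1$--handle
that effects this connected sum. We have
\[
\pi_1(M\conn\p W_1)=\pi_1(M)*\langle x_1,\ldots,x_a\rangle,
\]
where $x_i$ runs once over the $i$-th $1$--handle of $W$. Since $u$ is a marking,
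there is $w_i\in\pi_1(M)$ such that $x_iw_i$ maps to the identity of $\pi$.
Represent the elements $x_iw_i$ by disjoint framed circles $c_i$ that avoid the
$d_j$. We may arrange that $c_i$ meets the belt sphere of the $i$-th $1$--handle
transversely in one point and misses the other belt spheres. Let $M'$ be the
result of surgery on all the $c_i$ and all the $d_j$. We describe $M'$ in two
ways.

First perform the surgeries on the $d_j$. This shows that $M'$ is the outgoing
boundary of a bordism $U_1$, built on $M\sqcup Y$ from one $1$--handle and from
$2$--handles attached along the $c_i$. The map to $B\pi$ extends over $U_1$ by the
choice of the $c_i$, and $g\sqcup h_Y$ extends to a PSC metric on $U_1$ because
$2\le n-2$. By \eqref{E:Y}, the resulting metric and map on $M'$ represent the
right-hand side of \eqref{E:realize}.

Now perform the surgeries on the $c_i$ first. They cancel the $a$ one-handles, so
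the result is diffeomorphic to $M$, and its map to $B\pi$ is a marking. Each $d_j$
bounds a disk in $W$, so it is null-homotopic in $B\pi$, and hence in this copy of
$M$. By Lemma \ref{L:framing},
\[
M'\cong M\conn b\,(S^2\times S^{n-2}).
\]
Surgery on null-homotopic circles does not change the fundamental group, so the
map $M'\to B\pi$ is a marking. If $n=4$, this completes the proof with $r=b$.

If $n\ge5$, attach a $3$--handle along the sphere $S^2\times\{\mathrm{pt}\}$ in
each summand, with the product framing. This gives a bordism $U_2$ from $M'$ to
$M$. The PSC metric extends over $U_2$ because $3\le n-2$, and the map extends
because $\pi_2(B\pi)=0$. The inclusions of both ends of $U_2$ induce isomorphisms
of fundamental groups, so we obtain a metric and a marking on $M$ satisfying
\eqref{E:realize} with $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The group $\Gamma_n$ is finitely presented by Lemma \ref{L:fp}. Apply Proposition
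\ref{P:realize} with $W=X$. The resulting integer $r$ depends only on $n$, and it
is zero for $n\ge5$. Given $M$, choose a PSC metric $g$ and a marking
$u:M\to B\Gamma_n$. The maps $\phi_k$ yield PSC metrics $g_k$ and markings $u_k$
on the one manifold $M_r$, with
\[
[M_r,g_k,u_k]=[M,g,u]+y_k,\qquad k=1,2,\ldots
\]
These classes are distinct by Corollary \ref{C:distinct}. The group
$\Out(\Gamma_n)\times\{\pm1\}$ is finite by Proposition \ref{P:out}, so they lie
in infinitely many orbits. By Lemma \ref{L:orbit}, the metrics $g_k$ lie in
infinitely many components of $\Mp(M_r)$.
\end{proof}

\begin{remark}
A virtually abelian group is enough to obtain a disconnected moduli space in every
dimension $n\ge4$. Take $\pi=D_m\times\Z^\ell$ and $M=\p H$ as in Remark
\ref{R:exist}. Then $M_r$ has one PSC metric whose class is zero. By Propositions
\ref{P:parity} and \ref{P:realize}, it has another whose class is the non-zero
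element \eqref{E:kummer} with $\phi=\mathrm{id}$. These classes lie in different
orbits, so Lemma \ref{L:orbit} applies.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Free abelian fundamental groups}\label{S:abelian}

This section contains the proof of Theorem \ref{T:abelian}. The metrics will be
obtained by applying Proposition \ref{P:realize} to a torus. For $n\ge6$, tori are
used in the same way by Frenck and Hertl \cite[Theorem A]{FH} to produce
components of $\Rp(M)$; our task is to separate the metrics modulo all
diffeomorphisms. Throughout, $n\ge5$ and $T=T^{n+1}=B\Z^{n+1}$, and cohomology has
integer coefficients.

\subsection{A degree for manifolds with boundary}
Call a space with a map $u$ to $T$ \emph{thin} if $u^*$ vanishes on $H^j(T)$ for
all $j\ge3$. A space with the homotopy type of a $2$--complex is thin, and so is
any subspace of a thin space.

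Let $V$ be an $(n+1)$--manifold with a map $u:V\to T$ for which $\p V$ is thin.
Given $x\in H^3(T)$ and $y\in H^{n-2}(T)$, choose a lift
$\bar x\in H^3(V,\p V)$ of $u^*x$ and set
\[
\lambda_V(x,y)=\langle\,\bar x\cup u^*y,\,[V,\p V]\,\rangle\in\Z.
\]

\begin{lemma}\label{L:lambda}
The number $\lambda_V(x,y)$ does not depend on the lift $\bar x$. Moreover:
\begin{enumerate}
\item if $V$ is closed, then
$\lambda_V(x,y)=\deg(u)\cdot\langle x\cup y,[T]\rangle$;
\item if $V$ is thin, then $\lambda_V=0$;
\item if $V$ is obtained by gluing $V_1$ and $V_2$ along a union of boundary
components, and $\p V_1$ and $\p V_2$ are thin, then
$\lambda_V=\lambda_{V_1}+\lambda_{V_2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two lifts differ by the coboundary of a class $z\in H^2(\p V)$. The corresponding
numbers differ by $\pm\langle z\cup u^*y,[\p V]\rangle$, which is zero because
$n-2\ge3$ and $\p V$ is thin. Item (1) is immediate. Item (2) holds because
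$u^*y=0$. For (3), lift $u^*x$ to
\[
H^3(V,\p V_1\cup\p V_2)=H^3(V_1,\p V_1)\oplus H^3(V_2,\p V_2),
\]
and use this lift to compute all three terms.
\end{proof}

\subsection{An invariant of the moduli space}
Let $M=\p H$ be as in Theorem \ref{T:abelian}. The manifold $H$ is built on $M$
from handles of index at least $n-1$, so $\pi_1(M)\to\pi_1(H)$ is an isomorphism.
Every marking $u:M\to T$ therefore extends over $H$, and $M$ is thin.

We say that a PSC metric $g$ on $M$ \emph{bounds} if $[M,g,u]=0$. By Lemma
\ref{L:orbit}, this condition depends only on the component of $g$ in $\Mp(M)$. If
$g$ bounds, choose a PSC null-bordism $V$ of $(M,g,u)$, and let $s(g)\ge0$ be the
greatest common divisor of the values of $\lambda_V$.

\begin{lemma}\label{L:s}
The integer $s(g)$ depends only on the component of $g$ in $\Mp(M)$.
\end{lemma}

\begin{proof}
If $V'$ is another PSC null-bordism of $(M,g,u)$, then $Z=V\cup_M(-V')$ is a
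closed PSC manifold. By Theorem \ref{T:torus} and Lemma \ref{L:lambda}, we have
$\lambda_V-\lambda_{V'}=\lambda_Z=0$.

Up to homotopy, any other marking is the composition of $u$ with an automorphism
of $T$. We may use the same $V$ for it, and this permutes the values of
$\lambda_V$ up to sign. If $f$ is a diffeomorphism of $M$, then $V$ or $-V$ is a
PSC null-bordism of $(M,f^*g,u\circ f)$, so $s(f^*g)=s(g)$. Finally, moving $g$
along a path in $\Rp(M)$ amounts to attaching a concordance to $V$, which does not
change $\lambda_V$. The claim now follows from Lemma \ref{L:orbit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:abelian}]
Give $H$ a PSC metric by Theorem \ref{T:surgery}, and let $g$ be its restriction
to $M$. For $k\ge1$, carry out the construction in the proof of Proposition
\ref{P:realize} with $W=T$ and with $\phi:T\to T$ a map of degree $k$. We obtain a
PSC metric $g_k$ on $M$. In the notation of that proof, it has the PSC
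null-bordism
\[
V_k=\bigl(H\sqcup(-E)\bigr)\cup_{M\sqcup Y}U_1\cup_{M'}U_2.
\]

We claim that the pieces $H$, $U_1$ and $U_2$ are thin, and that so is $W_2$. The
map to $T$ is defined on the manifold $(H\sqcup W_2)\cup U_1$, which is built from
handles of index at most two. This manifold is thin, and hence so are its
subspaces $H$, $W_2$, $U_1$, $M$, $Y$ and $M'$. The bordism $U_2$ is the boundary
connected sum of $M\times[0,1]$ with copies of $D^3\times S^{n-2}$. Since $T$ is
aspherical and $n-2\ge3$, the map $U_2\to T$ factors up to homotopy through a
marking of $M$. Thus $U_2$ is thin as well.

Applying Lemma \ref{L:lambda} to the above decomposition of $V_k$, and then to
$W=W_2\cup_Y E$, we find that
\[
\lambda_{V_k}(x,y)=-\lambda_E(x,y)=-\lambda_W(x,y)
=-k\,\langle x\cup y,[T]\rangle.
\]
The pairing $\langle x\cup y,[T]\rangle$ takes the value one, so $s(g_k)=k$. By
Lemma \ref{L:s}, the metrics $g_k$ lie in distinct components of $\Mp(M)$.
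\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
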